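\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\Reg}{\mathcal R}
\newcommand{\fs}{\mathfrak s}

\begin{document}

\title[$p$-harmonic measure below the conformal exponent]
{$p$-harmonic measure lives on a set of $\sigma$-finite surface measure
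below the conformal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{31C45, 35J92, 31B25, 28A78}
\keywords{$p$-harmonic measure, Hausdorff dimension, Jones-Wolff theorem,
sup-convolution}

\begin{abstract}
Let $n\ge2$. We show that there is $p_0<n+1$ such that, for $p_0\le p\le n+1$
and every open set $\Omega\subset\ree$, each $p$-harmonic measure on
$\partial\Omega$ is carried by a set of $\sigma$-finite $H^n$ measure. The
result is quantitative, and it proves two conjectures of Akman, Lewis and Vogel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

This paper concerns the size of the set that carries $p$-harmonic measure in an
arbitrary open set $\Omega\subset\ree$, $n\ge 2$. We find an exponent $p_0(n)$,
strictly smaller than the conformal exponent $n+1$, such that for
$p_0\le p\le n+1$ this set may be taken to have $\sigma$-finite $H^n$ measure;
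see Theorem \ref{t1} and Corollary \ref{c1}. No regularity, thickness or
connectivity is assumed, and the conclusion comes with a scale invariant estimate
whose constants depend only on $n$.

We recall the earlier work. Planar harmonic measure has dimension at most $1$, by
theorems of Makarov \cite{Mak} and of Jones and Wolff \cite{JW}, and it lives on
a set of $\sigma$-finite length \cite{W1}. For $n\ge2$ its dimension is less than
$n+1$ \cite{Bo}, but it can exceed $n$ \cite{W2}. Lewis, Nystr\"om and Vogel
\cite{LNV} showed that the latter also happens for $p$-harmonic measure when
$p>2$ is close to $2$. They showed too that for $p\ge n+1$ the planar conclusion
returns, in sufficiently flat Reifenberg domains. Akman, Lewis and Vogel
\cite{ALV} then obtained $\sigma$-finiteness in every open set when $p>n+1$, and
for uniformly fat boundaries when $p=n+1$. They made two conjectures
\cite[Section 1]{ALV}. The first is that fatness is unnecessary when $p=n+1$. The
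second is that there is $p_0\in(2,n+1)$ such that $p$-harmonic measure always has
dimension at most $n$ when $p\ge p_0$. We prove both, the second in the stronger
$\sigma$-finite form.

The proofs in \cite{LNV,ALV} rest on the fact that $\log|\nabla u|$ is a
subsolution of the linearized equation. This is false for every $p<n+1$, already
for radial solutions. In the plane the conclusion is false as well: for each
$p<2$ there is a snowflake whose $p$-harmonic measure has dimension greater than
$1$ \cite{BL}. Thus the conformal exponent is the threshold when $n=1$, and our
theorem says that it is not the threshold in any higher dimension.

For further context, Hofmann, Le, Martell and Nystr\"om \cite{HLMN} showed that
on an Ahlfors-David regular boundary, scale invariant integrability of the
density of $p$-harmonic measure, to a power greater than $1$, forces uniform
rectifiability. Corollary \ref{c2} shows that in our range of $p$, an estimate
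with a power slightly less than $1$ holds with no geometric hypothesis at all.

\subsection{Statement of main results}
Let $\Omega\subset\ree$ be open and let $B$ be a ball. Let $u\ge0$ be
$p$-harmonic in $\Omega\cap B$, that is, a weak solution of
$\dv(|\nabla u|^{p-2}\nabla u)=0$. We say that $u$ \emph{vanishes on}
$\partial\Omega\cap B$ if $\phi u\in W^{1,p}_0(\Omega\cap B)$ for all
$\phi\in C_0^\infty(B)$. This is the setting of \cite{ALV}, and it includes
functions that vanish continuously. Extended by zero, $u$ is a subsolution in
$B$. Its \emph{$p$-harmonic measure} is the Radon measure $\mu$ on
$\partial\Omega\cap B$ given by
\begin{equation}\label{mu}
\int\phi\,d\mu=-\int|\nabla u|^{p-2}\nabla u\cdot\nabla\phi\,dx,
\qquad\phi\in C_0^\infty(B);
\end{equation}
see \cite[Chapter 21]{HKM}. We write
$\Theta^*(x)=\limsup_{r\to0}r^{-n}\mu(B(x,r))$.

\begin{theorem}\label{t1}
Let $n\ge2$. There are $p_0\in(2,n+1)$, $\alpha\in(0,1)$ and $C<\infty$,
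depending only on $n$, with the following property. Let $p_0\le p\le n+1$, let
$\Omega\subset\ree$ be open, and let $B=B(x_0,5r)$. Let $u\ge0$, $u\not\equiv0$,
be bounded and $p$-harmonic in $\Omega\cap B$ and vanish on
$\partial\Omega\cap B$. Set $D=(r^{-1}\sup_Bu)^{p-1}$. Then
\[
\mu\big(\{x\in B(x_0,r):\ \Theta^*(x)<\varepsilon D\}\big)
\le C\varepsilon^\alpha Dr^n,\qquad 0<\varepsilon\le1.
\]
\end{theorem}

\begin{corollary}\label{c1}
Let $n\ge2$ and $p_0\le p\le n+1$. Every $p$-harmonic measure of every open set
in $\ree$ is carried by a set of $\sigma$-finite $H^n$ measure. In particular,
its Hausdorff dimension is at most $n$.
\end{corollary}

\begin{corollary}\label{c2}
In the setting of Theorem \ref{t1}, let $E\subset B(x_0,r)$ be a Borel set with
$H^n(E)<\infty$ on which $d\mu=k\,dH^n$. Then
$\int_E(k/D)^{1-\alpha/2}\,dH^n\le C(n)\,r^n$.
\end{corollary}

We deduce Theorem \ref{t1} from the next estimate. By the coarea formula, it
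bounds $\int_{\{u=s\}}|\nabla u|^{p-1-\eta}\,dH^n$ on average in $\log s$.

\begin{theorem}\label{t2}
There is $\eta=\eta(n)>0$ such that, in the setting of Theorem \ref{t1}, with
$x_0=0$, $r=1$ and $u\le1$,
\begin{equation}\label{main}
\delta\int_{B(0,2)\cap\{u>0\}}u^{\delta-1}|\nabla u|^{p-\eta}\,dx\le C(n),
\qquad 0<\delta\le\eta.
\end{equation}
\end{theorem}

\begin{remark}
Together with \cite{ALV}, Corollary \ref{c1} covers all $p\ge p_0$. By
\cite{LNV}, $p_0(n)$ cannot be taken arbitrarily close to $2$. Our proof uses
compactness and gives no numerical value for $p_0$. We do not determine the
optimal exponent.
\end{remark}

\subsection{Brief outline of the proofs of the main results}
We replace $u$ by a sup-convolution $U_r$, which is close to the maximum of $u$
over balls of radius $r$. We differentiate $r^{-q}U_r(x)^\gamma$ in $r$, for
suitable $q$ and $\gamma$, and change variables from $x$ to the point $y$ where
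the supremum is attained. Each $y$ then contributes an amount that can be bounded
below in terms of the Hessian of $u$ at $y$. Lemma \ref{pointwise} shows that
this amount exceeds the integrand in \eqref{main} by a large multiple of a
quantity $\Psi(y)$, suitably weighted, which measures how far $u$ is from being
affine. There is a gain even for the Hessians of radial solutions. This is where
$n\ge2$ is used, and it is what lets us pass below $p=n+1$.

If $r$ ranged over all scales, different sheets of $\partial\Omega$ would
interact and we would lose a fixed amount of dimension. We therefore stop, for
each $x$, at a radius where $u$ has grown by a small fixed factor. Where $u$ is
nearly affine, the radius can be chosen so that the boundary term cancels, up to
a quadratic error. Proposition \ref{prop} bounds the total cost of stopping by a
fixed multiple of $\Psi$, which the gain then absorbs.

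\subsection{Organization of the paper}
Section \ref{s2} contains definitions and the statement of Proposition
\ref{prop}. Section \ref{s3} collects PDE estimates. In Section \ref{s4} we
estimate the contribution of one point. In Section \ref{s5} we prove the theorems
and corollaries, assuming Proposition \ref{prop}, which is proved in Section
\ref{s6}.

\subsection{Discussion of recent related work}
Colbrook and Sadeghi \cite{CS}, and independently Badger and Jain \cite{BJ}, have
shown that harmonic measure in $\ree$ has dimension less than $n+e^{-2}$. The
first paper studies maxima of potentials over expanding balls. The second counts
contacts with radial upper supports in two ways, and differentiates the envelope
in its scale parameter. Our starting identity is of the same kind as
\cite[(1.3)]{BJ}. What is added here, in order to reach dimension exactly $n$, is
the choice of profile, Lemma \ref{pointwise}, and the stopping argument. We do
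not improve those bounds for $p=2$.

The use of contact sets goes back to the Alexandrov-Bakelman-Pucci estimate; see
\cite{CC,Sa}. Lemma \ref{trunc} is a Lipschitz truncation in the spirit of
\cite{AF}. Our use of maximal functions follows the proofs of Hardy's inequality
for fat sets \cite{Le,Ha}.

\section{Sup-convolutions, flat points, and stopping radii}\label{s2}

Throughout, $n\ge2$, $n+\frac78\le p\le n+1$ and $0<\delta\le\eta\le\frac18$. We set
\[
\epsilon=n+1-p,\qquad q=p-\eta,\qquad\gamma=q-1+\delta,\qquad m=n+\tfrac12 ,
\]
so that $q\ge m+\frac14$. The constants $C,c$ depend only on $n$, unless we say
otherwise, and $C_\tau$ may depend also on the parameter $\tau$ below. Three
constants $s_0,\kappa_*,r_0\in(0,10^{-4})$, depending only on $n$, are fixed in
Section \ref{s6}. We write $B_r=B(0,r)$ and $M(x,r)=\sup_{B(x,r)}u$, and $\M$ is
the Hardy-Littlewood maximal operator. We fix $\zeta\in C_0^\infty(B_3)$ with
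$0\le\zeta\le1$ and $\zeta=1$ on $B_2$.

\begin{definition}[\textbf{Admissible functions}]
A function $u$ is \emph{admissible} in a ball if it is continuous and
non-negative there, and $p$-harmonic in $\{u>0\}$.
\end{definition}

Such a function is a subsolution in the ball. It is $C^1$ in $\{u>0\}$ \cite{To},
hence smooth in $\Reg=\{u>0,\ \nabla u\ne0\}$. When $u(y)>0$ we let
$A_y(z)=u(y)+\nabla u(y)\cdot(z-y)$ and $\lambda=|\nabla u|/u$. On $\Reg$ we set
\[
\nu=\frac{\nabla u}{|\nabla u|},\qquad \Pi=I-\nu\otimes\nu,\qquad
X=\frac{u\nabla^2u}{|\nabla u|^2},\qquad
w=u^\gamma\lambda^q=u^{\delta-1}|\nabla u|^q,
\]
and we put $w=0$ off $\Reg$. Let $a=X\nu\cdot\nu$, $b=1-a$ and
$\bar a=(p-1)a/n$. The equation reads $\tr X+(p-2)a=0$. Hence
\[
X=a\,\nu\otimes\nu-\bar a\,\Pi+X^\circ,\qquad \tr X^\circ=X^\circ\nu\cdot\nu=0,
\]
and an upper bound $\nabla^2u\le\Lambda I$ at a point of $\Reg$ implies
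$|\nabla^2u|\le C\Lambda$ there.

\begin{definition}[\textbf{The function $\Psi$}]
Given $K\ge1$, let $\G$ be the set of $y\in\Reg$ such that
\[
u(z)\le A_y(z)+Ku(y)\lambda(y)^2|z-y|^2
\]
for all $z$ in the domain of $u$ with $|z-y|<1/(K\lambda(y))$. Set
$\Psi=\min(|X|^2,|X|)$ on $\G$, and $\Psi=K$ on $\Reg\setminus\G$.
\end{definition}

Thus $\min(|X|^2,1)\le\Psi\le CK$. The function $\Psi$ is invariant under
dilations and under multiplication of $u$ by constants.

\begin{definition}[\textbf{Flat points}]\label{flat}
For $u(x)>0$, let
\[
\rho(x)=\inf\{r>0:\ M(x,4r)\ge(1+s_0/3)M(x,r)\}\in(0,\infty].
\]
When $\rho=\rho(x)$ is finite, let $W(x)=M(x,\rho)^\gamma\rho^{-q}$. To
\emph{normalize at $x$} is to replace $u$ by $u(x+\rho\,\cdot)/M(x,\rho)$. The
point $x$ is \emph{flat} if, after normalizing at $x$, there is an affine
function $\ell$ with $\sup_{B_1}\ell=1$ and $|\nabla\ell|=s_0/9$ such that
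\[
u\le\ell+\kappa_*\ \text{ in }B_{100},\qquad
\big|B_{100}\setminus\{y:\ u(y)>0,\ \|A_y-\ell\|\le\kappa_*\}\big|\le\kappa_* .
\]
Here $\|A\|=|A(0)|+|\nabla A|$ for an affine function $A$.
\end{definition}

Next let $0<\tau\le s_0/100$ and $0<\chi\le\tau^{1-p}/(100p)$. Put
$\tau'=\tau-\chi\tau^p$ and
\[
t(s)=\begin{cases}\chi s^p,&0\le s\le\tau,\\ s-\tau',&s>\tau,\end{cases}
\qquad
\tilde t(s)=st'(s)-t(s)=\begin{cases}(p-1)t(s),&s<\tau,\\ \tau',&s>\tau.\end{cases}
\]
Both functions are nondecreasing, and $t'\le1$. The function $h(s)=t(s)/s$
increases from $0$ to $1$. Define $g$ on $[0,1)$ by $g(0)=0$ and $g'=h^{-1}$.
Then $g'(\xi)=\tau'/(1-\xi)$ for $\xi\ge h(\tau)$, so $g(1^-)=\infty$. Let
\[
L(s)=g(h(s))=\int_0^s\tilde t(s')\,\frac{ds'}{s'},\qquad
Y(s)=e^{-\gamma L(s)}s^{-q}.
\]

\begin{definition}[\textbf{Sup-convolution}]
For $u(x)>0$, set
\[
U_r(x)=\max_{|y-x|<r}u(y)\,e^{-g(|y-x|/r)}\ \ge u(x).
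\]
A point $y$ at which the maximum is attained is a \emph{maximizer for} $(x,r)$.
\end{definition}

Let $y$ be a maximizer and let $s=r\lambda(y)$. The first order condition gives
$|y-x|=rh(s)$. Thus $y=x$ if $s=0$, and otherwise
\begin{equation}\label{P}
x=P_r(y):=y-\frac{t(r\lambda(y))}{\lambda(y)}\,\nu(y),\qquad
r^{-q}U_r(x)^\gamma=w(y)Y(s).
\end{equation}
Since $g(|y-x|/r)\le\log(\sup u/u(x))$, the ratio $|y-x|/r$ stays away from $1$,
and $U_r(x)$ is locally Lipschitz in $r$. At a point of differentiability,
freezing the maximizer gives
\begin{equation}\label{dr}
r\,\partial_r\log U_r(x)=h(s)\,g'(h(s))=t(s).
\end{equation}
In particular, for a.e. $r$ the number $s=s(x,r)$ does not depend on the
maximizer. We also write $P(y)=y-t(s_0)\nu(y)/\lambda(y)$.

\begin{definition}[\textbf{Stopping radius}]
Let $u$ be admissible in $B_4$, and let $x\in B_3$ with $u(x)>0$. We call $x$
\emph{matched} if $\rho(x)<r_0$, $x$ is flat, and for some
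$r\in[\rho(x),20\rho(x)]$ there is a maximizer $y$ for $(x,r)$ with
$r\lambda(y)=s_0$ and $|X(y)|\le1$. In that case $R(x)$ is the least such $r$, and
\[
\E(x)=\rho(x)^{-1}\big|\{r\in(\rho(x),R(x)):\ s(x,r)>s_0\}\big|\le20 .
\]
If $x$ is not matched, we set $R(x)=\min(\rho(x),r_0)$ and $\E(x)=1$.
\end{definition}

\begin{proposition}\label{prop}
One can choose $s_0,\kappa_*,r_0$, and constants $K_*,C_*$, depending only on
$n$, so that the following holds. If $u\le1$ is admissible in $B_4$,
$w\in L^1_{\rm loc}(B_4)$ and $K\ge K_*$, then
\[
\int_{\{u>0,\ \rho<r_0\}}\zeta W\E\,dx\le C_*\int\zeta w\Psi\,dy+C_* .
\]
\end{proposition}

It is essential that $C_*$ does not depend on $\tau$ or $K$.

\section{PDE estimates}\label{s3}

Let $u$ be a non-negative subsolution in $B(x,2r)$, with Riesz measure $\mu$. The
following estimates are standard, and uniform in our range of $p$
\cite[Chapter 3]{HKM}:
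\begin{gather}
\int_{B(x,r)}|\nabla u|^p\le Cr^{n+1-p}M(x,2r)^p,\qquad
\mu(B(x,r))\le Cr^{n+1-p}M(x,2r)^{p-1},\label{cacc}\\
\sup_{B(x,r)}(u-k)_+\le C\fint_{B(x,2r)}(u-k)_+,\qquad k\ge0.\label{locmax}
\end{gather}

\begin{lemma}\label{spheres}
Let $\varrho\ge1$, and let $f\in W^{1,m}(B_{2\varrho})$ vanish on $B_1$. If
$\sup_{\partial B_r}f\ge1$ for a.e. $r\in(\varrho,2\varrho)$, then
$\int|\nabla f|^m\ge c(n,\varrho)$. Consequently, if $u$ is a non-negative
subsolution near $\overline{B(x,8r)}$ and $M(x,r)\le k<k'\le M(x,4r)$, then
\begin{equation}\label{growth}
\Big(\frac{k'-k}r\Big)^m\le C\fint_{B(x,8r)}|\nabla u|^m1_{\{k<u<k'\}} .
\end{equation}
\end{lemma}

\begin{proof}
Since $m>n$, Morrey's inequality on spheres bounds the integral of $(1-f)_+^m$
over $B_{2\varrho}\setminus B_\varrho$ by a multiple of $\int|\nabla f|^m$.
Poincar\'e's inequality does the same for $|f|^m$. This proves the first claim.
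For the second, rescale $\min\{1,(u-k)_+/(k'-k)\}$ and use the maximum principle.
\end{proof}

\begin{lemma}\label{Wlem}
Let $u\le1$ be admissible in $B_4$.
\begin{enumerate}
\item[(a)] If $x\in B_3$, $u(x)>0$ and $r\le\min(\rho(x),r_0)$, then every
maximizer for $(x,r)$ has $r\lambda(y)\le s_0$.
\item[(b)] On $B_{7/2}\cap\{u>0,\ \rho<r_0\}$ we have $\int W\rho\le C$. If
$w\in L^1_{\rm loc}(B_4)$, then $W$ is integrable on this set.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $r'=|y-x|>0$. The point $y$ maximizes $u$ on
$\overline{B(x,r')}$. Compare $u$, on $B(x,2r')\setminus B(x,r')$, with the
radial solution having boundary values $M(x,r')$ and $M(x,2r')$. Since
$\int_1^2\xi^{-n/(p-1)}d\xi\ge\frac12$ and $r'<\rho(x)$, we get
\[
t(r\lambda(y))=r'\lambda(y)\le2\Big(\frac{M(x,2r')}{M(x,r')}-1\Big)
\le\frac{2s_0}3<t(s_0).
\]

(b) Apply \eqref{growth} with $r=\rho(x)$, $k=M(x,r)$ and $k'=(1+s_0/3)k$. Since
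$W=k^{\delta-1}(k/r)^q$ and $W\rho\le(k/r)^{q-1}$, we find
\[
W\le C\,\M\big(w^{m/q}1_{B_{15/4}}\big)^{q/m},\qquad
W\rho\le C\,\M\big(|\nabla u|^m1_{B_{15/4}}\big)^{(q-1)/m}.
\]
Now use the maximal theorem in $L^{q/m}$ and $L^{p/m}$, and \eqref{cacc}.
\end{proof}

\begin{lemma}\label{touch}
There is $C_0=C_0(n)$ with the following property. Let $u$ be admissible in
$B(y,C_0r)$, with $u(y)>0$ and $u\le A_y+\Lambda|\cdot-y|^2$ in that ball.
\begin{enumerate}
\item[(a)] If the same holds at $y'$, and $|y-y'|=r$, then
$|A_y-A_{y'}|\le C\Lambda r^2$ in $B(y,r)$. In particular
$|\nabla u(y)-\nabla u(y')|\le C\Lambda r$.
\item[(b)] Suppose that $\Lambda r\le c|\nabla u(y)|$ and $r\lambda(y)\le c$. If
$|z-y|=r$, then $B(z,r)\cap\Reg$ contains a set of measure $cr^{n+1}$ on which
$|u-A_y|\le C\Lambda r^2$ and $|\nabla u-\nabla u(y)|\le C\Lambda r$.
\end{enumerate}
The constants here do not involve $s_0$.
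\end{lemma}

\begin{proof}
Let $\mathcal P^\pm$ be the Pucci operators with ellipticity constants $1$ and
$n$. A $C^2$ function $\phi$ with $\mathcal P^+(\nabla^2\phi)<0$ is a
$p$-supersolution. By the comparison principle, $\mathcal P^+(\nabla^2u)\ge0$ in
the viscosity sense. So $f=A_y+\Lambda|\cdot-y|^2-u$ is non-negative, vanishes at
$y$, and satisfies $\mathcal P^-(\nabla^2f)\le C\Lambda$. By the weak Harnack
inequality \cite[Theorem 4.8]{CC}, $f\le C_1\Lambda r^2$ in $B(y,2r)$, outside a
set of measure $\frac1{10}|B_{r/4}|$.

In case (a), it follows that the affine function $A_y-A_{y'}$ is
$O(\Lambda r^2)$ on half of $B(y,r)$, hence on all of it.

In case (b), $f\le C_1\Lambda r^2$ at some point of $B(z,r/4)$. Hence, for each
$z'\in B(z,r/4)$, the function $f+4C_1\Lambda|\cdot-z'|^2$ attains its minimum
over $\overline{B(z,r)}$ at an interior point $y'$. There $f\le2C_1\Lambda r^2$,
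so $u(y')>0$, and $|\nabla f|\le C\Lambda r$, so $y'\in\Reg$. Also
$\nabla^2u(y')\le C\Lambda I$, so $|\nabla^2f(y')|\le C\Lambda$. Since
$z'=y'+\nabla f(y')/(8C_1\Lambda)$, the area formula shows that these points $y'$
form a set of measure at least $cr^{n+1}$.
\end{proof}

\section{Proof of Theorem \ref{t2}: preliminary arguments}\label{s4}

Let $u$ be admissible in $B_4$, and let $y\in\Reg$. We say that $y$ is
\emph{active at} $s$ if, with $r=s/\lambda(y)$, we have $r\le20r_0$ and $y$ is a
maximizer for $(x,r)$ for some $x\in B_3$. Set $\J(y,s)=|\det DP_r(y)|$ if $y$ is
active at $s\ne\tau$, and $\J(y,s)=0$ otherwise. Set also
\[
\theta=(1+\bar at)_+,\qquad\overline\J=\theta^n(1+b\tilde t\,)_+ .
\]
From now on $K=C_2/\tau$, where $C_2$ is a large dimensional constant.

\begin{lemma}\label{jac}
We have $\J\le\overline\J$. If $2\tau\le s\le3\tau$ and $|a|\le1/(10\tau)$, then
$\overline\J-\J\ge c\tau^2|X^\circ|^2$ for $y\in\G$, and $\overline\J-\J\ge c$
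for $y\notin\G$.
\end{lemma}

\begin{proof}
Let $y$ be active at $s\neq\tau$, and put $E=t\,\Pi+\tilde t\,\nu\otimes\nu$. We
have $\nabla^2\log u=\lambda^2(X-\nu\otimes\nu)$ and
$DP_r=I+E(\nu\otimes\nu-X)$. The last matrix is similar to
\[
N=N_0-E^{1/2}X^\circ E^{1/2},\qquad
N_0=(1+\bar at)\Pi+(1+b\tilde t\,)\nu\otimes\nu .
\]
The Hessian of $g(|\cdot-x|/r)$ at $y$ is $\lambda^2E^{-1}$, so maximality gives
$N\ge0$. Then $N_0\ge0$, and $N$ is singular if $N_0$ is. If $N_0>0$, the matrix
$N'=N_0^{-1/2}NN_0^{-1/2}$ is non-negative and has trace $n+1$. Therefore
\begin{equation}\label{amgm}
\J=\overline\J\det N'\le\overline\J\,(1-c|N'-I|^2).
\end{equation}
This proves the first claim.

Now let $2\tau\le s\le3\tau$ and $|a|\le1/(10\tau)$. The eigenvalues of $N_0$ lie
in $[\frac12,2]$, so $\overline\J\ge c$, and those of $E$ are comparable to
$\tau$. Suppose that $y$ is active. Since $\frac12\le h(s)\le\frac7{10}$, the
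Hessian of $g(|\cdot-x|/r)$ is at most $C\tau/r^2\le C\lambda^2/\tau$ in
$B(y,r/10)$. Exponentiating the inequality that expresses maximality, we get
$y\in\G$ if $C_2$ is large, and \eqref{amgm} gives the claim. If $y$ is not
active, then $\J=0$, and we need only recall that $\tau|X|\le C$ on $\G$.
\end{proof}

The contribution of $y$ will be the following quantity, in which the integral is
void if $s_1\ge s_0$:
\[
V(y,s_1)=s_1^{-q}-\int_{s_1}^{s_0}Y\J\,(q-\gamma t)\,\frac{ds}s
-Y(s_0)\,|\det DP(y)|\,1_{\{|X|\le1\}} .
\]

\begin{lemma}\label{pointwise}
Let $\tau$ be small depending on $n$, and let $\epsilon,\eta$ be small depending
on $n$ and $\tau$. One can choose $\chi\approx\tau^{2-p}$, independently of $u$,
so that for all $y\in\Reg$,
\[
\inf_{s_1>0}V(y,s_1)\ge-C_\tau/\eta,\qquad
\liminf_{s_1\to0}V(y,s_1)\ge\delta+c\log(1/\tau)\,\Psi(y).
\]
\end{lemma}

\begin{proof}
We write $dt=t'(s)\,ds$ and $I_k=\int_0^{s_0}Yt^k\,dt$. We may assume that
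$\tau^\epsilon,\tau^\eta\ge\frac12$. Let $\chi\tau^{p-2}$ range over a fixed
interval $[1/C_3,C_3]$. For small $\tau$, and then small $\eta$, we have
$Y\approx s^{-q}$ on $(0,s_0)$, and
\[
\eta I_0\approx\chi,\qquad I_1\approx\tau^{2-p},\qquad
I_2\ge c\int_{2\tau}^{s_0}s^{2-q}\,ds\ge c\log(1/\tau),
\]
with constants independent of $C_3$. Taking $C_3$ large, we can thus fix $\chi$,
by continuity, so that
\begin{equation}\label{tune}
\eta I_0=(p-1)I_1 .
\end{equation}
Note that $t(\tau)\approx\tau^2$.

Let $S$ be the supremum of those $s\le s_0$ for which $\overline\J>0$. Then
$\overline\J>0$ on $(0,S)$. For $s<\tau$ we have
$\overline\J\le\exp(n\bar at+b\tilde t\,)=e^{(p-1)t}$. If $S>\tau$, then
$|a|\le C\tau^{-2}$. So $\overline\J\le1+C_\tau t$ in all cases. Since
$\int_0^{s_0}ts^{-q-1}ds\le C_\tau/\eta$, the first assertion follows.

For the second, we use $sY'=-(q+\gamma\tilde t\,)Y$, $st'=t+\tilde t$, and the
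identities
\begin{gather*}
(1+b\tilde t\,)(q-\gamma t)-(1-bt)(q+\gamma\tilde t\,)=(t+\tilde t\,)(qb-\gamma),\\
\gamma-(q-1)b=n\bar a+\delta-\eta a,\qquad \bar a+b=1-\epsilon a/n .
\end{gather*}
They give, on $(0,S)$,
\[
-\frac d{ds}\big[Y\theta^n(1-bt)\big]=\frac Ys\,\overline\J\,(q-\gamma t)
+Yt'\big[\bar a(n-\epsilon a)\,t\,\theta^{n-1}+(\delta-\eta a)\theta^n\big].
\]
As $s\to0$, $s^{-q}-Y\theta^n(1-bt)=O(s^\eta)$. Hence
\begin{equation}\label{Vbar}
\begin{split}
\overline V&:=\lim_{s_1\to0}\Big(s_1^{-q}
-\int_{s_1}^{s_0}Y\overline\J\,(q-\gamma t)\frac{ds}s\Big)\\
&=\mathcal D+\bar a(n-\epsilon a)\int_0^SYt\,\theta^{n-1}dt
+(\delta-\eta a)\int_0^SY\theta^n\,dt,
\end{split}
\end{equation}
where $\mathcal D$ is the value of $Y\theta^n(1-bt)$ at $S$.

\smallskip\noindent\textbf{Case 1}: $S\le\tau$. Here $|X|>1$, so
$\liminf V\ge\overline V$. Put $T=t(S)\le C\tau^2$ and $z=aT$. Then
$-1-C\epsilon\le z\le1$. On $(0,S)$ we have $Yt=\chi s^\eta(1+O(\tau))$,
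$dt=pt\,ds/s$ and $\theta^n=1+O((s/S)^p)$. Therefore
\[
\int_0^SYt\,\theta^{n-1}dt\le CT^2Y(S),\qquad
\eta\int_0^SY\theta^n\,dt=pTY(S)\big(1+O(\tau+\eta)\big).
\]
By \eqref{Vbar} and Bernoulli's inequality,
\[
\overline V/Y(S)=(1+z)^{n+1}-(n+1)z+O(\tau+\epsilon+\eta)\ge\tfrac12 .
\]
Thus $\overline V\ge c\tau^{-2}$. This suffices, because $\Psi\le C/\tau$.

\smallskip\noindent\textbf{Case 2}: $S>\tau$. Here $|a|\le C_\tau$. Since
$\tilde t$ is constant for $s>\tau$, either $S=s_0$, or $\theta=0$ on $[S,s_0]$.
So the integrals in \eqref{Vbar} may be extended to $s_0$, and the second one is
$I_0+O(C_\tau|a|)$. By \eqref{tune}, $\eta aI_0=n\bar aI_1$. Hence
\[
\overline V-\mathcal D\ge\delta I_0
+n\bar a\int_0^{s_0}Yt\,(\theta^{n-1}-1)\,dt
-C_\tau\big((\epsilon+\eta)a^2+\delta\big).
\]
Because $n\ge2$, we have
$\bar a(\theta^{n-1}-1)\ge t\min(\bar a^2,|\bar a|)$. Also
$I_0\approx\chi/\eta$. So, for $\epsilon,\eta$ small depending on $\tau$,
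\begin{equation}\label{radial}
\overline V-\mathcal D\ge\delta+c\log(1/\tau)\min(a^2,|a|).
\end{equation}

If $\mathcal D<0$, then $S=s_0$, $\theta\le1$ and $bt(s_0)\le3$. Thus
$\mathcal D\ge-C$ always. If $|X|\le1$, then $S=s_0$ and
\[
DP=I+t(s_0)(I-2\nu\otimes\nu)(\nu\otimes\nu-X).
\]
At $X^\circ=0$ the determinant equals $\theta^n(1-bt)>0$, and its derivative with
respect to $X^\circ$ vanishes. So $Y(s_0)|\det DP|\le\mathcal D+C|X|^2$. In
either event,
\[
\liminf_{s_1\to0}V\ge\overline V-\mathcal D-C\Psi
+\int_{2\tau}^{3\tau}Y(\overline\J-\J)(q-\gamma t)\frac{ds}s .
\]
If $|a|>1/(10\tau)$, then $\Psi\le C|a|$, and \eqref{radial} finishes the proof.
Otherwise, by Lemma \ref{jac}, the last integral is at least
$c\tau^{2-q}|X^\circ|^2$ on $\G$, and at least $c\tau^{-q}$ off $\G$. Since
$q\ge\frac{11}4$ and $|X|\le C(|a|+|X^\circ|)$, we again conclude by
\eqref{radial}.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}, and of the corollaries}\label{s5}

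\subsection{Proof of Theorem \ref{t2}}
Suppose first that $u\le1$ is admissible in $B_4$ and that
$w\in L^1_{\rm loc}(B_4)$. Let $x\in B_3$ with $u(x)>0$, let $R=R(x)$, and let
$r_1>0$. By \eqref{dr} and $U_r\ge u$,
\begin{equation}\label{start}
u(x)^\gamma r_1^{-q}\le U_R(x)^\gamma R^{-q}
+\int_{r_1}^RU_r(x)^\gamma\big(q-\gamma t(s(x,r))\big)\frac{dr}{r^{q+1}},
\end{equation}
where the integral is void if $R\le r_1$. We multiply by $\zeta(x)$, integrate in
$x$, and split the right hand side into three parts.

First take the boundary term at unmatched points, and the part of the integral
where $s>s_0$. By Lemma \ref{Wlem}(a), the latter occurs only for matched $x$ and
$r>\rho(x)$, and then $U_r(x)\le2M(x,\rho(x))$ by flatness. So this part is at
most $C+C\int_{\{\rho<r_0\}}\zeta W\E$.

Next take the part of the integral where $s=0$. There $\nabla u(x)=0$ and
$U_r(x)=u(x)$. So it is at most $r_1^{-q}\int_{\{\nabla u=0\}}\zeta u^\gamma$,
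which cancels the same term on the left.

In what remains we change variables by \eqref{P}, using the area formula. For the
boundary term at matched points we use the map $P$. This part is at most
\[
\int w(y)\Big[\int_{r_1\lambda}^{s_0}\zeta(P_{s/\lambda}y)\,Y\J\,(q-\gamma t)\frac{ds}s
+\zeta(Py)\,Y(s_0)|\det DP|\,1_{\{|X|\le1\}}\Big]dy,
\]
where $y$ ranges over $\Reg\cap B_{7/2}$. We have
$|\zeta(P_{s/\lambda}y)-\zeta(y)|\le Ct(s)/\lambda$ and $\J\le C_\tau$. Replacing
both values of $\zeta$ by $\zeta(y)$ therefore costs at most
$C_\tau\eta^{-1}\int w/\lambda$. Since $w/\lambda\le|\nabla u|^{q-1}$, this is at
most $C_\tau/\eta$, by \eqref{cacc}.

Now $u^\gamma r_1^{-q}=w\,(r_1\lambda)^{-q}$ on $\Reg$. With Proposition
\ref{prop}, we have shown that
\[
\int\zeta w\,V(y,r_1\lambda(y))\,dy\le C_\tau/\eta+CC_*\int\zeta w\Psi .
\]
Let $r_1\to0$. By Lemma \ref{pointwise} and Fatou's lemma,
\[
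\int\zeta w\big(\delta+c\log(1/\tau)\Psi\big)\le C_\tau/\eta+CC_*\int\zeta w\Psi .
\]
The last integral is finite because $\Psi$ is bounded. Fix $\tau=\tau(n)$ small
enough for Lemma \ref{pointwise}, and such that $K\ge K_*$ and
$c\log(1/\tau)\ge CC_*$. Then fix $\eta=\eta(n)$ so that Lemma \ref{pointwise}
applies whenever $\epsilon\le\eta$, and set $p_0=n+1-\eta$. This proves
\eqref{main} under our extra assumptions.

We now remove them. If $u\le1$ is admissible in $B_4$ and $r<4$, then
\[
\int_0^1\int_{B_r\cap\{u>k\}}(u-k)^{\delta-1}|\nabla u|^q\,dx\,dk
\le\frac1\delta\int_{B_r}|\nabla u|^q<\infty .
\]
So \eqref{main} holds for $(u-k)_+$ for a.e. $k$, and hence for $u$, by Fatou's
lemma.

Finally let $u$ be as in the theorem. There are Lipschitz functions
$0\le\phi_j\le1$, compactly supported in $\Omega$, with $\phi_j\to u$ in
$W^{1,p}(B_4)$. Cover $\overline{B_4}\setminus\Omega$ by finitely many closed
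balls that miss the support of $\phi_j$, and let $O_j$ be their complement in
$B_4$. Let $u_j$ be $p$-harmonic in $O_j$ with $u_j-\phi_j\in W_0^{1,p}(O_j)$,
and extend it by zero. As $O_j$ has exterior balls, $u_j$ is admissible in $B_4$,
and $u_j\le1$. The functions $u+u_j-\phi_j$ lie in
$u+W_0^{1,p}(\Omega\cap B_4)$. They form a minimizing sequence for the
$p$-energy, since $\|\nabla u_j\|_p\le\|\nabla\phi_j\|_p$. By uniform convexity,
$u_j\to u$ in $W^{1,p}(B_4)$. Fatou's lemma, along a subsequence, gives
\eqref{main}.\qed

\subsection{Proof of Theorem \ref{t1}}
We may assume that $x_0=0$, $r=1$ and $\sup u=1$. Let $E$ be the set of
$x\in B_1\cap\operatorname{supp}\mu$ with $\Theta^*(x)<\varepsilon$. We first show
that for $\mu$-a.e. $x\in E$,
\begin{equation}\label{holder}
0<M(x,r)\le C_x\,r^{1/2},\qquad0<r<1 .
\end{equation}
Test \eqref{mu} with $\zeta$ times a mollification of $u$. The right hand side
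tends to $0$ with the mollification parameter, because
$\zeta u\in W^{1,p}_0(\Omega\cap B)$. So
$\liminf_{r\to0}\fint_{B(x,r)}u=0$ for $\mu$-a.e. $x\in B_1$. By differentiation
of measures,
\[
\int_{B(x,r)}|\nabla u|^p\le C_x\,\mu(B(x,r))\le C_x'\,r^n
\]
for $\mu$-a.e. $x\in E$. Poincar\'e's inequality and a telescoping sum give
$\fint_{B(x,r)}u\le C_xr^{1-1/p}$, and \eqref{holder} follows from
\eqref{locmax}.

For $0<k<1$, let $E_k$ be the set of $x\in E$ for which some $r=4^{-j}$, $j\ge2$,
satisfies
\[
M(x,r)\le k,\qquad M(x,4r)\ge\sqrt2\,k,\qquad\mu(B(x,r))\le\varepsilon r^n .
\]
For such $x$ and $r$, take the geometric mean of the last bound and \eqref{cacc},
with weight $\eta/(p-1)$ on the former. With $\alpha=\eta/n$, this and
\eqref{growth} give
\[
\mu(B(x,r/2))\le C\varepsilon^\alpha k^{q-1}r^{n+1-q}
\le\frac{C\varepsilon^\alpha}k\int_{B(x,r/2)}
\M\big(|\nabla u|^m1_{B_2\cap\{k<u<2k\}}\big)^{q/m}.
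\]
By Besicovitch's covering theorem and the maximal theorem,
\[
\mu(E_k)\le\frac{C\varepsilon^\alpha}k\int_{B_2\cap\{k<u<2k\}}|\nabla u|^q .
\]
Theorem \ref{t2} now yields
\begin{equation}\label{levels}
\delta\int_0^1\mu(E_k)\,k^{\delta-1}dk\le C\varepsilon^\alpha .
\end{equation}

Let $x\in E$ satisfy \eqref{holder}, and put $M_j=M(x,4^{-j})$. For large $j$, a
level $k\in[M_j,M_{j-1}]$ has $x\in E_k$ unless $k>M_{j-1}/\sqrt2$. By
\eqref{holder}, at most $T/\log2+C_x$ of these intervals meet $[e^{-T},1]$. So
the set of $k\in[e^{-T},1]$ with $x\notin E_k$ has $dk/k$-measure at most
$T/2+C_x$. An integration by parts gives
\[
\liminf_{\delta\to0}\ \delta\int_0^11_{E_k}(x)\,k^{\delta-1}dk\ge\tfrac12 .
\]
By Fatou's lemma and \eqref{levels}, $\mu(E)\le C\varepsilon^\alpha$.\qed

\subsection{Proof of Corollaries \ref{c1} and \ref{c2}}
Non-negative subsolutions are locally bounded, so Theorem \ref{t1} gives
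$\Theta^*>0$ $\mu$-a.e. Each set $\{\Theta^*\ge1/j\}$ has locally finite $H^n$
measure \cite[Theorem 6.9]{Mat}. This proves Corollary \ref{c1}.

In the setting of Corollary \ref{c2}, $\Theta^*\le Ck$ at $H^n$-a.e. point of
$E$, by differentiation of measures and \cite[Theorem 6.2]{Mat}. Hence, by
Theorem \ref{t1} and \eqref{cacc},
$\mu(E\cap\{k<\varepsilon D\})\le C\min(\varepsilon^\alpha,1)Dr^n$ for all
$\varepsilon>0$. It follows that $\int_E(k/D)^{-\alpha/2}d\mu\le CDr^n$, which is
the claim.\qed

\section{Proof of Proposition \ref{prop}}\label{s6}

We begin with a Poincar\'e inequality for the map $y\mapsto A_y$. Let $\ell$ be a
non-constant affine function. Let $Q$ be a bounded convex open set, and let $Q^+$
be a compact neighborhood of $\overline Q$ on which $\ell>0$. Fix $\kappa>0$ so
small that $\|A-\ell\|\le3\kappa$ implies $\frac12\le A/\ell\le2$ on $Q^+$, and
$\frac12\le|\nabla A|/|\nabla\ell|\le2$. For $u$ admissible in a ball containing
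$Q^+$, set
\[
T=\{y\in Q^+:\ u(y)>0,\ \|A_y-\ell\|\le3\kappa\},\qquad\fs=\int_T\Psi\,dy .
\]
Let $\Phi$ be a Lipschitz function on the space of affine functions, possibly
vector valued, supported in $\{\|A-\ell\|\le\kappa\}$. We read $\Phi(A_y)=0$
where $u(y)=0$.

\begin{lemma}\label{trunc}
If $K$ is large, there are a Lipschitz function $F$ on $Q$, and a set $Z$
disjoint from $\G\cap T$, such that $F(y)=\Phi(A_y)$ on $Q\setminus Z$ and
\[
|Z|+\int_Q\min(|\nabla F|^2,|\nabla F|)+\int_Q|F-\bar F|^2\le C\fs,
\qquad\bar F=\fint_QF .
\]
Here $C$, and the lower bound for $K$, depend only on $n,\ell,Q,Q^+,\kappa$ and
the Lipschitz constant of $\Phi$.
\end{lemma}

\begin{proof}
The set $\G\cap T$ is compact. At its points Lemma \ref{touch} applies with
$\Lambda=CK$ and $r\le2c_1/K$, if $c_1$ is small. Let $\mathcal N$ be the set of
points of $Q$ within distance $c_1/K$ of
$\{y\in\G\cap T:\|A_y-\ell\|\le\kappa\}$, and let
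\[
Z=(\mathcal N\setminus T)\cup(T\setminus\G).
\]
By the definition of $\Psi$, $|T\setminus\G|\le\fs/K$.

Let $z\in\mathcal N\setminus T$, let $y$ be a nearest point of $\G\cap T$, and
let $r=|z-y|\le c_1/K$. If $c_1$ is small, Lemma \ref{touch}(a) gives
$\|A_y-\ell\|\le2\kappa$, and then Lemma \ref{touch}(b) gives
$|B(z,r)\cap T|\ge cr^{n+1}$. The ball $B(z,r)$ misses $\G\cap T$. By Vitali's
covering lemma, $|\mathcal N\setminus T|\le C|T\setminus\G|$. Thus
$|Z|\le C\fs/K$.

The function $\Phi(A_y)$ is $CK$-Lipschitz on $Q\setminus Z$. Indeed, let
$y,y'\in Q\setminus Z$, with $\Phi(A_y)\ne0$ and $|y-y'|<c_1/K$. Then both points
lie in $\G\cap T$, and Lemma \ref{touch}(a) applies. Let $F$ be an extension with
$|F|\le C$ and $|\nabla F|\le CK$. Almost everywhere, $|\nabla F|\le C|X|$ on
$\G\cap T$, and $\nabla F=0$ on the rest of $Q\setminus Z$. This gives the
gradient estimate.

Finally, write $|\nabla F|=f_1+f_2$, with $\|f_1\|_1+\|f_2\|_2^2\le C\fs$. On the
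convex set $Q$, $|F-\bar F|$ is bounded by a multiple of the Riesz potential of
order one of $f_1+f_2$. That operator is bounded on $L^1(Q)$ and on $L^2(Q)$.
Since $F$ is bounded, the last estimate follows.
\end{proof}

\subsection{Flat points}
Here we use Lemma \ref{trunc} with $\ell$ as in Definition \ref{flat},
$Q=B_{100}$, $Q^+=\overline{B_{101}}$ and $\kappa=s_0/100$.

\begin{lemma}\label{flatlem}
Let $s_0$, and then $\kappa_*$, be small enough, and let $K$ be large. Suppose
that $u$ has been normalized at a flat point. Let $\mathcal F$ be the set of flat
points $x\in B_1$, with $\frac12\le\rho(x)\le2$, that occur in the integral in
Proposition \ref{prop}. Then $\int_{\mathcal F}\E\le C\fs$.
\end{lemma}

\begin{proof}
We may assume that $\fs\le\kappa_*$. In this proof $C$ may depend on $s_0$, but
not on $\kappa_*$, and $C_n$ depends on neither. We write $o(1)$ for quantities
that tend to $0$ with $\kappa_*$. Let $\mathcal A(\xi)=|\xi|^{p-2}\xi$.

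\smallskip\noindent\textbf{Step 1}: a Lipschitz substitute for the flux. Apply
Lemma \ref{trunc} to $\Phi(A)=(1-4\|A-\ell\|/\kappa)_+$. By flatness the mean of
the resulting function is at least $\frac12$. So $\|A_y-\ell\|<\kappa/4$ in $Q$,
outside a set of measure $C\fs$. Next apply the lemma to a function $\Phi$ that
equals $\mathcal A(\nabla A)$ for $\|A-\ell\|\le\kappa/2$. The resulting field
$F$ equals $\mathcal A(\nabla u)$, and so has zero divergence, outside a set of
measure $C\fs$. Hence
\begin{equation}\label{flux}
\int_Q|\dv F|+\int_Q|F-\bar F|^2\le C\fs .
\end{equation}
By flatness, $\bar F=\mathcal A(e)$ with $e=\nabla\ell+o(1)$.

\smallskip\noindent\textbf{Step 2}: most points are contact points. Let
$\mathcal B=\beta_0^{-1}D\mathcal A(e)$, a positive definite matrix, with
$\beta_0=\beta_0(n,s_0)$ small. For $x\in\overline{B_{50}}$, maximize
\[
u(y)-e\cdot y-\tfrac12\mathcal B^{-1}(y-x)\cdot(y-x)
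\]
over $y\in\overline Q$, and let $\C$ be the set of all the maximum points. By
flatness, such a point has $|y-x|=o(1)$ and $\|A_y-\ell\|=o(1)$. Moreover
$x=y-\mathcal B(\nabla u(y)-e)$ and $\nabla^2u(y)\le\mathcal B^{-1}$. If
$\beta_0$ is small, then for $y\in\C$,
\begin{equation}\label{contact}
|X(y)|\le1,\qquad u\le A_y+u(y)\lambda(y)^2|\cdot-y|^2\ \text{ in }Q .
\end{equation}
Thus $\C\subset\G\cap T$. On $\C$ we have $\Psi=|X|^2$, $F=\mathcal A(\nabla u)$,
and
\[
x-y=-\beta_0^{-1}(F-\bar F)+O(|F-\bar F|^2).
\]
Since $\tr(D\mathcal A(\nabla u)\nabla^2u)=0$, we also have
\[
0\le\det(I-\mathcal B\nabla^2u)\le e^{-\tr(\mathcal B\nabla^2u)}
\le1+C|F-\bar F|\,|X| .
\]
Take $\phi\in C_0^\infty(B_{50})$ with $\phi=1$ on $B_{25}$. The area formula and
\eqref{flux} give
\[
\int\phi^2\le\int_\C\phi^2-\beta_0^{-1}\int_\C\nabla(\phi^2)\cdot(F-\bar F)+C\fs .
\]
By \eqref{flux}, the integral of $\nabla(\phi^2)\cdot(F-\bar F)$ over all of $Q$
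is $O(\fs)$. Its integral over $Q\setminus\C$ is at most
$\frac{\beta_0}2\int_{Q\setminus\C}\phi^2+C\fs$ in absolute value. We conclude
that
\begin{equation}\label{most}
|B_{25}\setminus\C|\le C\fs .
\end{equation}

\smallskip\noindent\textbf{Step 3}: contact points are maximizers. Let $y\in\C$,
$r\le10$, $x=P_r(y)$ and $v=\nabla u(y)/u(y)$. The Legendre transform $G^*$ of
$G(z)=g(|z|/r)$ has gradient $t(r|\xi|)\xi/|\xi|^2$, and its Hessian is at most
$r/|\xi|$. Also $y-x=\nabla G^*(v)$. So for $|z-x|<r$ and $|\xi|\le\lambda/2$,
\[
G(z-x)\ge(v+\xi)\cdot(z-x)-G^*(v+\xi)
\ge G(y-x)+(v+\xi)\cdot(z-y)-\frac r\lambda|\xi|^2 .
\]
Choose $\xi=\lambda(z-y)/(4r)$. Since $r\lambda\le2s_0$, \eqref{contact} gives
\[
G(z-x)-G(y-x)\ge v\cdot(z-y)+\lambda^2|z-y|^2\ge\log u(z)-\log u(y).
\]
That is, $y$ is a maximizer for $(x,r)$.

\smallskip\noindent\textbf{Step 4}: conclusion. By \eqref{contact} and Lemma
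\ref{touch}(a), the field $v=\nabla u/u$ is $C_ns_0^2$-Lipschitz on $\C$. (For
distant pairs of points use $\|A_y-\ell\|=o(1)$.) Its values lie in the ball of
radius $|\nabla\ell|/20$ about $\nabla\ell$. Extend $v$ to $\ree$, keeping these
two properties. This extends the maps $P$ and $P_r$, $r\le10$. Each of them
differs from the identity by a map of size at most $10$ and Lipschitz constant
$C_ns_0\le\frac12$. So they are bi-Lipschitz maps onto $\ree$, and \eqref{most}
gives
\begin{equation}\label{cover}
|B_1\setminus P(\C)|+|B_1\setminus P_r(\C)|\le C\fs,\qquad r\le10 .
\end{equation}

Let $x=P(y)\in\mathcal F$ with $y\in\C$, and let $r_*=s_0/\lambda(y)\in[8,10]$.
By Step 3, $x$ is matched and $R(x)\le r_*$. Suppose that $r<r_*$ and
$x=P_r(y')$ with $y'\in\C$. Since $|P_r(y)-P_{r_*}(y)|\le r_*-r$, we have
$|y-y'|\le2(r_*-r)$. For small $s_0$ this gives
\[
r\lambda(y')\le s_0-(r_*-r)\big(\lambda(y)-C_ns_0^2\big)\le s_0 .
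\]
As $y'$ is a maximizer for $(x,r)$, it follows that
$\E(x)\le2\,|\{r\in(0,10):x\notin P_r(\C)\}|$. The lemma follows from
\eqref{cover} and Fubini's theorem.
\end{proof}

The constants $s_0$ and $\kappa_*$ are now fixed.

\subsection{Points that are not flat}

\begin{lemma}\label{alt}
For each $\beta\in(0,1)$ there is $N\ge10^3$ with the following property. Let
$K\ge N$, let $u$ be admissible in $B_{2N}$ and normalized at $0$, and suppose
that $0$ is not flat. Then one of the following holds.
\begin{enumerate}
\item[(i)] The integral of $\Psi$ over
$B_N\cap\{1/N\le u\le N,\ 1/N\le\lambda\le N\}$ is at least $1/N$.
\item[(ii)] The set of non-flat points $x\in B_{400}$ with $u(x)\ge\frac12$ and
$\beta/16\le\rho(x)\le\beta$ has measure at least $c\beta^m$.
\end{enumerate}
The constant $c$ does not depend on $\beta$.
\end{lemma}

\begin{proof}
Suppose that $u_j$ is a counterexample for $N=j$, with its own $p$ and $K$. We
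pass to subsequences freely. The sets $\{u_j\ge2\}$ converge, locally in the
Hausdorff sense, to a closed set $\Gamma$, possibly empty, that misses $B_4$. Let
$O$ be the component of $\ree\setminus\Gamma$ that contains $B_4$. By
\eqref{cacc}, $u_j\to u$ weakly in $W^{1,2}_{\rm loc}(O)$ and a.e. The images of
Lebesgue measure on $O$ under $y\mapsto(y,u_j,\nabla u_j)$ converge to a measure
$dy\otimes\delta_{u(y)}\otimes\pi_y$, where $\pi_y$ is a probability measure with
barycenter $\nabla u(y)$.

Let $(y_0,k,\xi)$ be in the support of this measure, with $k>0$ and $\xi\ne0$.
Put $\ell(z)=k+\xi\cdot(z-y_0)$. Apply Lemma \ref{trunc} with
$\Phi(A)=(\kappa-\|A-\ell\|)_+$, on any convex open $Q\ni y_0$ compactly
contained in $\{\ell>0\}$. Since (i) fails, $\fs\to0$. So the functions
$\Phi(A_y)$ associated with $u_j$ converge in measure on $Q$ to a constant. By
the choice of $\ell$, that constant is $\kappa$. Hence the tangent functions of
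$u_j$ converge to $\ell$, locally in measure, on the whole half-space
$\{\ell>0\}$.

Distinct functions $\ell$ obtained in this way have disjoint half-spaces, so
there are at most two. At a.e. point of $O$ outside these half-spaces, either
$u=0$ or $\pi_y=\delta_0$, so $\nabla u=0$. As $O$ is connected, $u$ is either a
constant or the sum of the functions $\ell_+$. In particular $u$ is continuous,
and \eqref{locmax} gives
\begin{equation}\label{hartogs}
u_j\le u+o(1)\quad\text{uniformly on compact subsets of }O .
\end{equation}
Therefore $\sup_{B_1}u=1$ and $\sup_{B_4}u\le1+s_0/3$. So $u$ agrees in
$O\cap B_{500}$ with a single affine function $\ell$, possibly constant, with
$\sup_{B_1}\ell=1$ and $|\nabla\ell|\le s_0/9$. Note that
$|\ell-1|\le\frac1{100}$ on $B_{500}$.

If $\Gamma$ missed $\overline{B_{100}}$, then \eqref{hartogs} would give
$\sup_{B_4}\ell=1+s_0/3$, that is, $|\nabla\ell|=s_0/9$. Then $0$ would be flat
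for large $j$. So $\Gamma$ meets $\overline{B_{100}}$. By the maximum principle,
it meets every sphere $\partial B_r$ with $r>100$. Apply Lemma \ref{spheres},
with $\varrho=200$, to
\[
f=\min\{1,\ (2-2\dist(\cdot,O^c)/\beta)_+\}.
\]
We find that the set
\[
H=\{x\in O\cap B_{400}:\ \beta/2<\dist(x,\Gamma)<\beta\}
\]
has measure at least $c\beta^m$.

Let $j$ be large. At least half of the points $x\in H$ satisfy
$|u_j(x)-\ell(x)|\le s_0/20$. Fix such an $x$, and compute $M$ and $\rho$ for
$u_j$. By \eqref{hartogs}, $M(x,\beta/4)\le\ell(x)+s_0/20$. This gives
$\rho(x)\ge\beta/16$. On the other hand $M(x,4\beta)\ge2$, which gives
$\rho(x)\le\beta$. Finally,
\[
M(x,\rho)\le(1+s_0/3)M(x,\rho/4)\le\tfrac{11}{10},\qquad M(x,100\rho)\ge2,
\]
so $x$ is not flat. Thus (ii) holds for $u_j$, a contradiction.
\end{proof}

\subsection{End of the proof}
We fix $\beta$ below, depending only on $n$. We then take $N$ from Lemma
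\ref{alt}, set $r_0=1/(100N)$, and take $K_*\ge N$ large enough for Lemma
\ref{flatlem}. All points $x$ considered have $u(x)>0$ and $\rho(x)<r_0$. Put
$\zeta_-(x)=\inf_{B(x,N\rho(x))}\zeta$. Then $\zeta\le\zeta_-+CN\rho$. By Lemma
\ref{Wlem}(b), it is enough to estimate $\int\zeta_-W\E$.

Let $\mathcal F_j$ be the set of flat $x\in B_3$ with
$2^{-j-1}<\rho(x)\le2^{-j}$. Choose a maximal $2^{-j-1}$-separated subset
$\{x_i\}$, and let $\rho_i=\rho(x_i)$. On $\mathcal F_j\cap B(x_i,\rho_i)$ we
have $W\le CW(x_i)$. Undoing the normalization in Lemma \ref{flatlem}, we get
\[
\int_{\mathcal F_j\cap B(x_i,\rho_i)}\zeta_-W\E
\le C\int_{B(x_i,101\rho_i)\cap\{c\le\lambda\rho_i\le C\}}\zeta w\Psi .
\]
The sets on the right have bounded overlap in $i$ and $j$. So the flat points
contribute at most $C\int\zeta w\Psi$.

Let $\mathcal N$ be the set of non-flat points; there $\E=1$. For
$x\in\mathcal N\cap B_3$, write $\rho=\rho(x)$. Since $q-m\ge\frac14$, Lemma
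\ref{alt} gives
\begin{multline*}
\zeta_-(x)W(x)\le\frac{C(N)}{\rho^{n+1}}
\int_{B(x,N\rho)}\zeta w\Psi\,1_{\{1/N\le\lambda\rho\le N\}}\,dy\\
+\frac{C\beta^{1/4}}{\rho^{n+1}}\int_{\mathcal N\cap B(x,400\rho)}
\zeta(x')W(x')\,1_{\{\beta\rho/16\le\rho(x')\le\beta\rho\}}\,dx' .
\end{multline*}
Integrate in $x$. In the first term, $y$ determines $\rho(x)$ up to a factor
$N^2$. In the second, $x'$ determines it up to a factor $16$. By Fubini's theorem
and Lemma \ref{Wlem}(b),
\[
\int_{\mathcal N}\zeta W\le C(N)\Big(1+\int\zeta w\Psi\Big)
+C\beta^{1/4}\int_{\mathcal N}\zeta W,
\]
with $C$ independent of $\beta$. The last integral is finite, again by Lemma
\ref{Wlem}(b). We fix $\beta$ so that $C\beta^{1/4}\le\frac12$ and absorb it.
This proves Proposition \ref{prop}.\qed

\begin{thebibliography}{HLMN}

\bibitem[AF]{AF} E. Acerbi and N. Fusco, Semicontinuity problems in the calculus
of variations, {\it Arch. Rational Mech. Anal.} {\bf 86} (1984), 125--145.

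\bibitem[ALV]{ALV} M. Akman, J. Lewis and A. Vogel, Hausdorff dimension and
$\sigma$ finiteness of $p$-harmonic measures in space when $p\ge n$,
{\it Nonlinear Anal.} {\bf 129} (2015), 198--216, {\em arXiv:1306.5617}.

\bibitem[BJ]{BJ} M. Badger and R. Jain, Universal dimension drop for harmonic
measure, preprint, {\em arXiv:2612.15393}.

\bibitem[BL]{BL} B. Bennewitz and J. Lewis, On the dimension of $p$-harmonic
measure, {\it Ann. Acad. Sci. Fenn. Math.} {\bf 30} (2005), 459--505.

\bibitem[Bo]{Bo} J. Bourgain, On the Hausdorff dimension of harmonic measure in
higher dimension, {\it Invent. Math.} {\bf 87} (1987), 477--483.

\bibitem[CC]{CC} L. Caffarelli and X. Cabr\'e, {\it Fully Nonlinear Elliptic
Equations}, AMS Colloquium Publications {\bf 43}, 1995.

\bibitem[CS]{CS} Colbrook and Sadeghi, A dimension-independent gap for harmonic
measure, preprint, {\em arXiv:2612.11001}.

\bibitem[Ha]{Ha} P. Haj\l asz, Pointwise Hardy inequalities,
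{\it Proc. Amer. Math. Soc.} {\bf 127} (1999), 417--423.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, {\it Nonlinear
Potential Theory of Degenerate Elliptic Equations}, Dover, 2006.

\bibitem[HLMN]{HLMN} S. Hofmann, P. Le, J. M. Martell and K. Nystr\"om, The
weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform
rectifiability, {\it Anal. PDE} {\bf 10} (2017), 513--558.

\bibitem[JW]{JW} P. Jones and T. Wolff, Hausdorff dimension of harmonic measures
in the plane, {\it Acta Math.} {\bf 161} (1988), 131--144.

\bibitem[Le]{Le} J. Lewis, Uniformly fat sets, {\it Trans. Amer. Math. Soc.}
{\bf 308} (1988), 177--196.

\bibitem[LNV]{LNV} J. Lewis, K. Nystr\"om and A. Vogel, On the dimension of
$p$-harmonic measure in space, {\it J. Eur. Math. Soc.} {\bf 15} (2013),
2197--2256.

\bibitem[Mak]{Mak} N. Makarov, On the distortion of boundary sets under conformal
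mappings, {\it Proc. London Math. Soc.} {\bf 51} (1985), 369--384.

\bibitem[Mat]{Mat} P. Mattila, {\it Geometry of Sets and Measures in Euclidean
Spaces}, Cambridge University Press, 1995.

\bibitem[Sa]{Sa} O. Savin, Small perturbation solutions for elliptic equations,
{\it Comm. Partial Differential Equations} {\bf 32} (2007), 557--578.

\bibitem[To]{To} P. Tolksdorf, Regularity for a more general class of quasilinear
elliptic equations, {\it J. Differential Equations} {\bf 51} (1984), 126--150.

\bibitem[W1]{W1} T. Wolff, Plane harmonic measures live on sets of
$\sigma$-finite length, {\it Ark. Mat.} {\bf 31} (1993), 137--172.

\bibitem[W2]{W2} T. Wolff, Counterexamples with harmonic gradients in
$\mathbb R^3$, in {\it Essays on Fourier Analysis in Honor of Elias M. Stein},
Princeton University Press, 1995, 321--384.

\end{thebibliography}
\end{document}
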